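\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Macdonald polynomials of reflection groups]{Macdonald polynomials of complex reflection groups as characters of Cherednik algebra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every complex reflection group and every real parameter, we show that the irreducible modules of the restricted Cherednik algebra have canonical filtrations whose characters satisfy Macdonald-type triangularity conditions and compute the signature of the contravariant form. For $G(r,1,n)$ we obtain all wreath Macdonald polynomials in this way.
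\end{abstract}

\maketitle

\section{Introduction}

The \emph{wreath Macdonald polynomials} of Haiman \cite{Hai2} are virtual characters $\tilde H_\lambda$ of the group $W=G(r,1,n)\subseteq \mathrm{GL}(\hh)$, with coefficients in $\QQ(q,t)$. They are defined by asking that the products
$$\tilde H_\lambda \cdot \sum_i (-q)^i [\Lambda^i \hh^*] \qquad\text{and}\qquad \tilde H_\lambda \cdot \sum_i (-t)^{-i} [\Lambda^i \hh^*]$$
be triangular in opposite directions. For $r=1$ they are the modified Macdonald polynomials, which the $n!$ theorem \cite{Hai} realizes as characters of Garsia-Haiman modules. For $r>1$, Bezrukavnikov and Finkelberg \cite{BeFi} realized them as characters of fibers of Procesi bundles. Griffeth \cite{Gri} showed that the $n!$ theorem holds if and only if $\tilde H_\lambda$ is the character of the irreducible Cherednik algebra module $L(\lambda)$ of $S_n$, with the filtration generated by its invariant vector. He has recently proved these equivalent statements directly \cite{Gri2}, again for $S_n$. The problem of connecting the modules of $G(r,1,n)$ to wreath Macdonald polynomials is raised at the end of \cite{Gri}. Mathi\"a and Thiel \cite{MaTh}, extending work of Gordon \cite{Gor}, treated the specialization $t=q^{-1}$ and recorded the two-variable problem as open.

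Theorem~\ref{main} extends the character formula of \cite{Gri} to all complex reflection groups, all real parameters, and all irreducible modules of the restricted Cherednik algebra. The filtration generated by an invariant vector gives the wrong answer already for $G(2,1,2)$, and we replace it by the unique filtration with semistable associated graded module. Its character satisfies two triangularity conditions, which determine it whenever $\lambda$ is alone in its Calogero-Moser family. This gives a Macdonald positivity theorem that applies also to groups, such as the exceptional Weyl groups, for which there is no symplectic resolution and hence no Procesi bundle. The same character computes the signature of the contravariant form. Theorem~\ref{wreath} then solves the problem from \cite{Gri}, for every $r$-core. In that case the existence of some filtration with the right character is implicit in Losev's deformations of Procesi bundles \cite{Los}. Here the filtration is defined from the module alone, and its character is computed without geometry.

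From \cite{Gri2} we take the rotation \eqref{rotation} and the idea of verifying its relations with a minimal metric and a trace identity. We run the rotation in the opposite direction, starting from a module that is stable in the sense of King \cite{Kin}. The construction of the filtration is modeled on Simpson's for bundles with connection \cite{Sim}, and the sign rule has the form of the conjecture of Schmid and Vilonen for Hodge modules \cite{ScVi}. For $S_n$, the character is identified in \cite{Gri,Gri2} by showing that the associated graded module is a Garsia-Haiman module. That route is not available for other groups, and we obtain the character from a comparison of two Koszul Laplacians, equation \eqref{laplace}.

\section{Stable modules and irreducible representations of the restricted Cherednik algebra}

\subsection{} Let $W\subseteq \mathrm{GL}(\hh)$ be a finite group generated by complex reflections. Fix a basis $y_1,\dots,y_n$ of $\hh$ that is orthonormal for a $W$-invariant inner product, and let $x_1,\dots,x_n$ be the dual basis of $\hh^*$. A \emph{parameter} is a conjugation-invariant function $s\mapsto c_s\in\CC$ on the reflections of $W$. With sums over all reflections, put
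$$k_{ij}=\sum_s c_s \la x_i-s(x_i),y_j\ra\, s,\qquad k=\sum_i k_{ii},\qquad z=\sum_s c_s\, s .$$
The elements $k$ and $z$ are central in $\CC W$, and we write $z(\nu)$ for the scalar by which $z$ acts on $\nu\in\Irr W$. The rational Cherednik algebra $H_c$ (with Planck constant zero) is the quotient of $T(\hh^*\oplus\hh)\rtimes W$ by the relations
$$[x_i,x_j]=0,\qquad [y_i,y_j]=0,\qquad [x_i,y_j]=k_{ij}.$$
For $W=S_n$ and $c=1$ it is the algebra of \cite{Gri}. It is graded with $x_i$, $W$, $y_i$ in degrees $1$, $0$, $-1$, and multiplication $\CC[\hh]\otimes\CC W\otimes\CC[\hh^*]\to H_c$ is bijective \cite[Theorem 1.3]{EtGi}.

\subsection{}\label{standard} For $\lambda\in\Irr W$, let $\Delta_c(\lambda)=H_c\otimes_{\CC[\hh^*]\rtimes W}\lambda$, where $\lambda$ sits in degree $0$ and is killed by the $y_i$. It has a unique irreducible graded quotient $L_c(\lambda)$, whose piece of lowest degree is $\lambda$. These modules are finite-dimensional, and they are the irreducible modules of the restricted Cherednik algebra \cite[Proposition 4.3]{Gor}.

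We write $\lambda\sim\nu$, and say that $\lambda$ and $\nu$ lie in the same (Calogero-Moser) \emph{family}, if the center of $H_c$ acts by the same character on $L_c(\lambda)$ and $L_c(\nu)$. Homogeneous central elements of non-zero degree kill both modules, so only those of degree zero matter. These act by scalars on the modules $\Delta_c(\lambda)$ as well. For example, the relations show that the Euler element $\sum_i x_iy_i-z$ is central, and it acts on $\Delta_c(\lambda)$ by $-z(\lambda)$. Thus $\lambda\sim\nu$ implies $z(\lambda)=z(\nu)$.

\subsection{} A parameter is \emph{real} if $c_{s^{-1}}=\overline{c_s}$ for all $s$. From now on $c$ is real, and $k_{ij}$, $k$, $z$ and $\sim$ refer to $c$. Denoting adjoints by $\dagger$, we have $k_{ij}^\dagger=k_{ji}$, $k^\dagger=k$ and $z^\dagger=z$ in every unitary representation of $W$. The module $L_c(\lambda)$ has a \emph{contravariant form}: a $W$-invariant Hermitian form for which $x_i$ is adjoint to $y_i$. It is unique up to a real scalar, and we take it to be positive definite on $\lambda$.

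\subsection{} Let $A=H_0=\CC[x_1,\dots,x_n,y_1,\dots,y_n]\rtimes W$. As in \cite{Gri}, we give $x_i$ bidegree $(1,1)$ and $y_i$ bidegree $(1,-1)$. By a \emph{bigraded module} we mean a finite-dimensional bigraded $A$-module $M=\bigoplus M^{l,d}$. Its character is
$$\ch M=\sum_{l,d}\,[M^{l,d}]\,q^{(l+d)/2}\,t^{(l-d)/2},$$
with brackets denoting classes in the representation ring of $W$. So $q$ records the degree in $x$ and $t$ the degree in $y$. For a finite-dimensional $W$-module $M$ define the real numbers
$$\theta(M)=\tr_M(k)\qquad\text{and}\qquad \delta(M)=\tr_M\Big(\sum_{i,j}k_{ij}k_{ji}-k^2\Big).$$
A bigraded module $M$ is \emph{semistable} if $\theta(M)=0$ and $\theta(M')\le 0$ for all bigraded submodules $M'$. It is \emph{stable} if moreover $M\neq0$ and the inequality is strict for $0\neq M'\neq M$.

\subsection{} Let $c'$ be any parameter, real or not, and let $L$ be a finite-dimensional graded $H_{c'}$-module with $\theta(L)=0$. A \emph{good filtration} of $L$ is an increasing sequence $(F_l)_{l\in\ZZ}$ of graded $W$-submodules, equal to $0$ for $l\ll0$ and to $L$ for $l\gg0$, such that $x_iF_l+y_iF_l\subseteq F_{l+1}$ for all $i$ and $l$. Then $\gr L$ is a bigraded module, whose piece of bidegree $(l,d)$ is the degree $d$ part of $\gr^lL=F_l/F_{l-1}$. The \emph{weight} of the filtration is $\wt(F)=\sum_l\theta(F_l)$. Put
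$$E(u)=\sum_i(-u)^i[\Lambda^i\hh^*].$$
Our main result is the following.

\begin{theorem}\label{main}
Let $c$ be real and let $\lambda\in\Irr W$. Let $c'$ be any parameter such that $L=L_{c'}(\lambda)$ is isomorphic to $L_c(\lambda)$ as a $W$-module, for instance $c'=c$.
\begin{itemize}
\item[(a)] Up to a shift of indices, $L$ has exactly one good filtration $F$ with $\gr L$ semistable, and $F$ is also the only good filtration of maximal weight. Index it so that the degree zero piece $\lambda$ lies in $\gr^0L$. Then $R_c(\lambda)=\gr L$ is stable, is concentrated in bidegrees with $l+d$ even, and up to isomorphism does not depend on $c'$.
\item[(b)] The map $\lambda\mapsto R_c(\lambda)$ is a bijection from $\Irr W$ to the set of stable modules with $\delta=0$, taken up to isomorphism and shift. This set contains every stable module that affords the regular representation of $W$.
\item[(c)] The character $f=\ch R_c(\lambda)$ satisfies
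\begin{equation}\label{triangular}
\begin{aligned}
f\cdot E(q)&\in\QQ(q,t)\{[\nu] \mid z(\nu)>z(\lambda)\ \text{or}\ \nu\sim\lambda\},\\
f\cdot E(t^{-1})&\in\QQ(q,t)\{[\nu] \mid z(\nu)<z(\lambda)\ \text{or}\ \nu\sim\lambda\}.
\end{aligned}
\end{equation}
If $\lambda$ is alone in its family, then $R_c(\lambda)$ affords the regular representation, and \eqref{triangular} determines $f$ up to a factor in $\QQ(q,t)$.
\item[(d)] For $c'=c$, the contravariant form is non-degenerate on every $F_l$, and it is definite of sign $(-1)^{(l+d)/2}$ on the degree $d$ part of $F_l\cap F_{l-1}^\perp$. Hence its graded $W$-equivariant signature is $f(-q,q^{-1})$.
\item[(e)] If $W$ is a Coxeter group and $\lambda$ is alone in its family, then $[\det]\cdot f(q^{-1},t^{-1})$ is a monomial times $f$. In particular there is an integer $m$ with $\dim\gr^lL=\dim\gr^{m-l}L$ for all $l$.
\end{itemize}
\end{theorem}

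We call $F$ the \emph{canonical filtration} attached to $c$. Part (c) contains a positivity statement in which Cherednik algebras do not appear. Suppose that $z(\nu)\ne z(\lambda)$ for all $\nu\neq\lambda$, so that $\nu\sim\lambda$ means $\nu=\lambda$. Then \eqref{triangular} has a unique solution in which the trivial character has coefficient $1$. The coefficient of each $[\nu]$ in it is a Laurent polynomial in $q,t$ with non-negative integer coefficients summing to $\dim\nu$.

\subsection{}\label{definition} Now let $W=G(r,1,n)$ and $\hh=\CC^n$. Let $\zeta=e^{2\pi\sqrt{-1}/r}$, and let $\zeta_j\in W$ multiply the $j$th coordinate by $\zeta$. The set $\Irr W$ is indexed by $r$-tuples $\lambda=(\lambda^0,\dots,\lambda^{r-1})$ of partitions of total size $n$, the component $\lambda^i$ corresponding to the eigenvalue $\zeta^i$ of the $\zeta_j$. Fix a tuple $\gamma=(\gamma_0,\dots,\gamma_{r-1})$ of integers that are distinct modulo $r$. Let $\pi_\gamma(\lambda)$ be the partition $\pi$ for which $\{\pi_j-j\mid j\geq1\}$ is a translate of
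\begin{equation}\label{beads}
\{r(\lambda^i_j-j)+\gamma_i \mid 0\le i<r,\ j\ge1\}.
\end{equation}
The $r$-core of $\pi_\gamma(\lambda)$ depends only on $\gamma$, and its $r$-quotient is $\lambda$, with the components listed in an order that depends only on $\gamma$. Every core and every order arise. Write $\nu\ge_\gamma\lambda$ if $\pi_\gamma(\nu)$ dominates $\pi_\gamma(\lambda)$. The \emph{wreath Macdonald polynomial} $\tilde H^\gamma_\lambda$ is defined by the conditions
\begin{equation}\label{haiman}
\begin{aligned}
\tilde H^\gamma_\lambda\cdot E(q)&\in\QQ(q,t)\{[\nu]\mid\nu\ge_\gamma\lambda\},\\
\tilde H^\gamma_\lambda\cdot E(t^{-1})&\in\QQ(q,t)\{[\nu]\mid\nu\le_\gamma\lambda\},
\end{aligned}
\end{equation}
and by giving the trivial character coefficient $1$. Its existence was conjectured in \cite[7.2.19]{Hai2} and proved in \cite{BeFi} for every core, with one order of the components. The other orders are due to Losev \cite{Los,Los2}; see \cite[\S1.2]{OrSh}.

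Call a real parameter $c$ \emph{adapted} to $\gamma$ if all its families are singletons and $\nu>_\gamma\mu$ implies $z(\nu)>z(\mu)$.

\begin{theorem}\label{wreath}
Let $W=G(r,1,n)$. For every $\gamma$ there are adapted parameters. Let $c$ be one, and let $c'$ be any parameter such that $L=L_{c'}(\lambda)$ affords the regular representation, for instance $c'=c$ or $c'$ generic. Give $L$ the canonical filtration attached to $c$, and shift $\gr L$ so that the trivial representation has bidegree $(0,0)$. Then
$$\ch \gr L=\tilde H^\gamma_\lambda(q,t).$$
For the tuples $\gamma$ treated in \cite{BeFi}, the bigraded module $\gr L$ is isomorphic, up to shift, to the fiber of the Procesi bundle at the torus-fixed point $\lambda$.
\end{theorem}

We prove Theorem~\ref{main} in \ref{traces}--\ref{unique} and Theorem~\ref{wreath} in \ref{adapted}--\ref{procesi}.

\subsection{}\label{traces} We begin with two trace identities. Let $M$ be a finite-dimensional module for $T(\hh^*\oplus\hh)\rtimes W$, so that the $x_i$ and $y_i$ act $W$-equivariantly but need satisfy no other relation. Put $K_{ij}=[x_i,y_j]$. On $n\times n$ arrays of operators on $M$, consider the symmetric bilinear form
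$$B(a,b)=\sum_{i,j}\tr(a_{ij}b_{ji}-a_{ii}b_{jj}).$$
Write $\mathbf K=(K_{ij})$ and $\mathbf k=(k_{ij})$, so that $B(\mathbf k,\mathbf k)=\delta(M)$. We claim that
\begin{equation}\label{identities}
B(\mathbf K,\mathbf K)=-\sum_{i,j}\tr\big([x_i,x_j][y_i,y_j]\big)\qquad\text{and}\qquad B(\mathbf K,\mathbf k)=0.
\end{equation}
Since $\tr([a_1,a_2][a_3,a_4])=\tr(a_1[a_2,[a_3,a_4]])$, the Jacobi identity gives
$$\tr\big([a_1,a_2][a_3,a_4]+[a_1,a_3][a_4,a_2]+[a_1,a_4][a_2,a_3]\big)=0.$$
Substituting $(x_i,y_j,x_j,y_i)$ and summing over $i,j$ proves the first formula. For the second, let $\epsilon\neq1$ be the non-trivial eigenvalue of a reflection $s$ on $\hh^*$. The contribution of $s$ to $B(\mathbf K,\mathbf k)$ is $c_s$ times
$$\sum_{j}\tr\big([x_j-s(x_j),y_j]\,s\big)-(1-\epsilon)\sum_j\tr\big([x_j,y_j]\,s\big).$$
This does not depend on the choice of dual bases, so we may assume that $s(x_1)=\epsilon x_1$ and $s(x_j)=x_j$ for $j>1$. The terms with $j=1$ cancel. The others vanish, because $s$ commutes with $x_j$.

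If $M$ is an $H_c$-module, then $\mathbf K=\mathbf k$ and $k$ is a sum of commutators. Hence
\begin{equation}\label{vanish}
\theta(M)=\delta(M)=0\quad\text{for every finite-dimensional $H_c$-module $M$.}
\end{equation}

\subsection{}\label{metric} From now on $X_i$ and $Y_i$ denote the commuting operators by which $x_i,y_i\in A$ act on a bigraded module $M$. A \emph{metric} on $M$ is a $W$-invariant positive definite Hermitian form for which the $M^{l,d}$ are mutually orthogonal. We write $\|U\|^2=\tr(U^\dagger U)$. We claim that a stable module has a metric for which
\begin{equation}\label{moment}
\sum_i\big([X_i^\dagger,X_i]+[Y_i^\dagger,Y_i]\big)=k.
\end{equation}
This is King's version \cite[\S6]{Kin} of the Kempf-Ness theorem. We give the proof because $\theta$ need not be rational.

Start with any metric. Let $G$ be the group of automorphisms of $M$ as a bigraded $W$-module, and for $g\in G$ set
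$$\varphi(g)=\sum_U\|gUg^{-1}\|^2+\tr\big(k\log(g^\dagger g)\big),$$
where $U$ runs over the $X_i$ and $Y_i$. As $k$ is a scalar on each isotypic component, the last term is a homomorphism $G\to\mathbb R$. It vanishes on scalars because $\theta(M)=0$. By polar decomposition, every value of $\varphi$ therefore has the form $\varphi(e^\xi)$ with $\xi\in\mathrm{Lie}(G)$ self-adjoint and traceless. Let $\xi\neq0$ be such an operator, with eigenvalues $a_1<\dots<a_p$, so that $p\geq 2$. Let $U_{ij}$ be the block of $U$ mapping the $a_j$-eigenspace to the $a_i$-eigenspace. Then
$$\varphi(e^{u\xi})=\sum_U\sum_{i,j}e^{2u(a_i-a_j)}\|U_{ij}\|^2+2u\tr(k\xi)$$
is a convex function of $u$. It tends to $+\infty$ with $u$ if some $U_{ij}$ with $i>j$ is non-zero. Otherwise the sum $M_j$ of the first $j$ eigenspaces is a bigraded submodule, and we reach the same conclusion because stability gives
$$\tr(k\xi)=-\sum_{j<p}(a_{j+1}-a_j)\,\theta(M_j)>0.$$
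Thus the set of $\xi$ with $\varphi(e^\xi)\le\varphi(1)$ is closed, is star-shaped about $0$, and contains no ray from $0$. So it is compact, and $\varphi$ attains its minimum at some $g_0$.

After replacing the metric by $(g_0\,\cdot\,,g_0\,\cdot\,)$ we may assume $g_0=1$. Let $K$ be the left side of \eqref{moment}. The derivative of $\varphi(e^{u\xi})$ at $u=0$ is $2\tr(\xi(k-K))$, and it must vanish. The operator $k-K$ is self-adjoint and traceless, commutes with $W$, and preserves the bigrading. Taking $\xi=k-K$ proves \eqref{moment}.

\subsection{}\label{rotate} Let $M$ be a bigraded module with a metric satisfying \eqref{moment}. Following \cite{Gri2}, define new operators on $M$ by
\begin{equation}\label{rotation}
x_i=X_i+Y_i^\dagger\qquad\text{and}\qquad y_i=Y_i-X_i^\dagger .
\end{equation}
They are $W$-equivariant because our bases are orthonormal, so \ref{traces} applies to them. Since the $X$'s and $Y$'s commute,
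$$K_{ij}=[X_j^\dagger,X_i]+[Y_i^\dagger,Y_j]=K_{ji}^\dagger,\qquad [x_i,x_j]=[X_i,Y_j^\dagger]-[X_j,Y_i^\dagger]=[y_i,y_j]^\dagger .$$
Equation \eqref{moment} says that $\sum_i(K_{ii}-k_{ii})=0$, and therefore
$$B(\mathbf K-\mathbf k,\mathbf K-\mathbf k)=\sum_{i,j}\|K_{ij}-k_{ij}\|^2 .$$
Expanding the left side with \eqref{identities}, we obtain
\begin{equation}\label{defect}
\sum_{i,j}\big\|[x_i,y_j]-k_{ij}\big\|^2+\sum_{i,j}\big\|[x_i,x_j]\big\|^2=\delta(M).
\end{equation}

If $\delta(M)=0$, it follows that \eqref{rotation} makes the space $M$ into an $H_c$-module, which we denote by $M^{\mathrm{rot}}$. It is graded by $d$. The operators $X_i,Y_i$ raise $l$ by one and their adjoints lower it by one. Hence the subspaces
\begin{equation}\label{hodge}
\bigoplus_{l'\le l}\ \bigoplus_d M^{l',d}
\end{equation}
form a good filtration of $M^{\mathrm{rot}}$, whose associated graded module is $M$.

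\subsection{}\label{existence} Let $L$ be as in Theorem~\ref{main}. By \eqref{vanish} applied to $L_c(\lambda)$, we have $\theta(L)=\delta(L)=0$. Good filtrations exist, for example those with a single step. If $F_l=F_{l+1}$, then $F_l$ is an $H_{c'}$-submodule and so equals $0$ or $L$. Thus fewer than $\dim L$ terms contribute to $\wt(F)$, and the weight takes only finitely many values. Let $F$ have maximal weight.

Given a bigraded submodule $M'\subseteq\gr L$, let $F'_l\subseteq F_{l+1}$ be the preimage of $M'\cap\gr^{l+1}L$. Then $F'$ is a good filtration, and $\wt(F')=\wt(F)+\theta(M')$. So $\theta(M')\le0$, and $\gr L$ is semistable.

In a non-zero semistable module, a minimal non-zero bigraded submodule with $\theta=0$ is stable and has semistable quotient. Hence $\gr L$ has a filtration with stable subquotients. Let $M$ be their direct sum. By \ref{metric} it has a metric satisfying \eqref{moment} for which the summands are orthogonal. Since $\delta(M)=\delta(L)=0$, we get a graded $H_c$-module $M^{\mathrm{rot}}$, isomorphic to $L$ as a graded $W$-module. Its piece of lowest degree is $\lambda$, so it has $L_c(\lambda)$ as a subquotient. The dimensions agree, and therefore
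\begin{equation}\label{same}
M^{\mathrm{rot}}\cong L_c(\lambda).
\end{equation}
Each stable summand of $M$ is an $H_c$-submodule of $M^{\mathrm{rot}}$, so there is only one. Thus $\gr L=M$ is stable. In particular it is indecomposable, so $l+d$ has constant parity on it.

\subsection{} Next suppose that $F$ is any good filtration of $L$ with $\gr_FL$ semistable, and that $F'$ is another good filtration. For $j\in\ZZ$ the space
$$M_j=\bigoplus_l\,(F_l\cap F'_{l+j}+F_{l-1})/F_{l-1}$$
is a bigraded submodule of $\gr_FL$. Put
$$G_{l,l'}=(F_l\cap F'_{l'})/(F_{l-1}\cap F'_{l'}+F_l\cap F'_{l'-1}).$$
As $W$-modules, $\gr^l_FL\cong\bigoplus_{l'}G_{l,l'}$, $\gr^{l'}_{F'}L\cong\bigoplus_lG_{l,l'}$, and $M_j/M_{j-1}\cong\bigoplus_lG_{l,l+j}$. Summation by parts, using $\theta(L)=0$, gives
$$\wt(F')-\wt(F)=-\sum_{l,l'}(l'-l)\,\theta(G_{l,l'})=\sum_j\theta(M_j)\le0 .$$
So $F$ has maximal weight, and $\gr_FL$ is stable by \ref{existence}. If $F'$ also has maximal weight, then every $M_j$ is $0$ or $\gr_FL$. In that case $G_{l,l'}$ is non-zero for only one value of $l'-l$, which means that $F'$ is a shift of $F$.

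Finally, by \eqref{same} and \eqref{hodge}, the stable module $\gr L$ is also the associated graded module of a good filtration of $L_c(\lambda)$. The uniqueness just proved, applied with $c'=c$, shows that it does not depend on $c'$. This proves (a).

\subsection{}\label{baby} For (b), let $M$ be stable with $\delta(M)=0$, and form $M^{\mathrm{rot}}$. A graded $H_c$-submodule $N\subseteq M^{\mathrm{rot}}$ inherits a filtration from \eqref{hodge}. Then $\gr N$ is a bigraded submodule of $M$, with $\theta(\gr N)=0$ by \eqref{vanish}. So $N$ is zero or everything. Hence $M^{\mathrm{rot}}$ is a shift of some $L_c(\lambda)$, and $M$ is a shift of $R_c(\lambda)$ by (a). We recover $\lambda$ as the part of $M$ where $d$ is smallest.

The invariants $\CC[\hh]^W$ are central in $H_c$ \cite[Proposition 3.6]{Gor}. The quotient of $\Delta_c(\lambda)$ by those of positive degree is an $H_c$-module $\overline\Delta_c(\lambda)$, and by Chevalley's theorem it affords $\dim\lambda$ copies of the regular representation. So $\delta(\CC W)=0$ by \eqref{vanish}, which completes the proof of (b).

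\subsection{} For the rest of the proof of Theorem~\ref{main}, write $R=R_c(\lambda)$, fix a metric $(\cdot,\cdot)$ on it satisfying \eqref{moment}, and identify $L_c(\lambda)$ with $R^{\mathrm{rot}}$. The canonical filtration is then \eqref{hodge}. Let $\eta$ act on $R^{l,d}$ by $(-1)^{(l+d)/2}$. It anticommutes with $X_i$ and commutes with $Y_i^\dagger$ and $W$, so
$$(\eta x_iv,v')=\big((-X_i+Y_i^\dagger)\eta v,v'\big)=(\eta v,y_iv').$$
Thus $(\eta\,\cdot,\cdot)$ is the contravariant form; it is positive on $\lambda=R^{0,0}$. The spaces $R^{l,d}$ are mutually orthogonal for it, and it is definite of sign $(-1)^{(l+d)/2}$ on each. This proves (d).

\subsection{} We turn to (c). Give $\Lambda\hh^*$ the inner product for which the monomials in the $x_i$ are orthonormal. Let $e_i$ be exterior multiplication by $x_i$ and let $\iota_i=e_i^\dagger$, so that $\iota_ie_j+e_j\iota_i=\delta_{ij}$. On $C=R\otimes\Lambda\hh^*$ consider the differentials
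$$P=\sum_iX_i\otimes\iota_i\qquad\text{and}\qquad Q=\sum_iY_i\otimes e_i .$$
They commute with the diagonal action of $W$. The homology of $P$ is the Koszul homology $H_*(x;R)$, and that of $Q$ is the Koszul cohomology $H^*(y;R)$. These are isomorphic to the kernels of the positive semidefinite operators $\Box_P=PP^\dagger+P^\dagger P$ and $\Box_Q=QQ^\dagger+Q^\dagger Q$. We claim that
\begin{equation}\label{laplace}
\Box_Q-\Box_P=z(\nu)-z(\lambda)\quad\text{on the $\nu$-isotypic component of $C$.}
\end{equation}

The corresponding differentials for the $H_c$-action are
$$D'=\sum_ix_i\otimes\iota_i=P+Q^\dagger\qquad\text{and}\qquad D=\sum_iy_i\otimes e_i=Q-P^\dagger .$$
Their anticommutator is given by a computation familiar from \cite{DuOp} and \cite{Ciu}:
\begin{align*}
D'D+DD'&=\sum_ix_iy_i\otimes1-\sum_{i,j}k_{ij}\otimes e_j\iota_i\\
&=\Big(\sum_ix_iy_i-z\Big)\otimes1+\sum_sc_s\,s\otimes s .
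\end{align*}
In the second step we used that $\sum_{i,j}\la x_i-s(x_i),y_j\ra e_j\iota_i$ acts on $\Lambda\hh^*$ as $1-s$, which is clear in an eigenbasis of the reflection $s$. By \ref{standard}, the last expression acts on the $\nu$-isotypic component by $z(\nu)-z(\lambda)$. On the other hand,
$$D'D+DD'=(\Box_Q-\Box_P)+(PQ+QP)-(PQ+QP)^\dagger,$$
and the three terms change the degree $l$ on $R$ by $0$, $2$ and $-2$. Taking the part that preserves $l$ proves \eqref{laplace}.

\subsection{} By \eqref{laplace}, if $\nu$ occurs in $\ker\Box_P$ then $z(\nu)\ge z(\lambda)$, and if it occurs in $\ker\Box_Q$ then $z(\nu)\le z(\lambda)$. Suppose that it occurs in one of them and that $z(\nu)=z(\lambda)$. The two Laplacians then agree on the $\nu$-isotypic component, so some copy of $\nu$ is killed by all of $P$, $P^\dagger$, $Q$, $Q^\dagger$. It is therefore killed by $D$ and $D^\dagger$, and so it survives in the cohomology $H^*(y;L_c(\lambda))$ of $D$. Since $H_c$ is free over $\CC[\hh^*]\rtimes W$, the Koszul resolution of $\nu$ gives
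\begin{equation}\label{ext}
\Hom_W\big(\nu,H^*(y;N)\big)=\Ext^*_{H_c}(\Delta_c(\nu),N)
\end{equation}
for every $H_c$-module $N$. For $N=L_c(\lambda)$ the right side vanishes unless each central element of degree zero acts by the same scalar on both arguments. Hence $\nu\sim\lambda$. We have shown that
\begin{equation}\label{homological}
\begin{aligned}
\nu\text{ occurs in }H_*(x;R)&\ \Longrightarrow\ z(\nu)>z(\lambda)\text{ or }\nu\sim\lambda,\\
\nu\text{ occurs in }H^*(y;R)&\ \Longrightarrow\ z(\nu)<z(\lambda)\text{ or }\nu\sim\lambda.
\end{aligned}
\end{equation}
The differential $P$ is homogeneous if $\Lambda^i\hh^*$ is given weight $q^i$, and $Q$ is homogeneous if it is given weight $t^{-i}$. The two Euler characteristics are $f\cdot E(q)$ and $f\cdot E(t^{-1})$, so \eqref{triangular} follows.

\subsection{}\label{unique} Assume now that $\lambda$ is alone in its family. Then all composition factors of $\overline\Delta_c(\lambda)$ are isomorphic to $L_c(\lambda)$. By \ref{baby}, $L_c(\lambda)$ therefore affords $\dim L_c(\lambda)^W$ copies of the regular representation. The space $L_c(\lambda)^W$ is an irreducible module for the spherical subalgebra of $H_c$, which is commutative \cite[Theorem 1.6]{EtGi}. So there is exactly one copy.

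Let $V$ be the span of the $[\nu]$ with $z(\nu)>z(\lambda)$. The class function $E(q)$ takes the non-zero values $\det_{\hh^*}(1-qw)$, so it is invertible. The matrix of multiplication by $E(t^{-1})/E(q)$ in the basis $\Irr W$ has entries in $\QQ(q)[t^{-1}]$, and it becomes the identity at $t=q^{-1}$. Its diagonal block corresponding to $V$ is thus invertible. Suppose that $g$ solves \eqref{triangular} and that $[\lambda]$ has coefficient zero in $g\cdot E(q)$. Then $g\cdot E(q)$ lies in $V$ and is killed by this block, so $g=0$. Hence the solutions form a space of dimension at most one, and (c) is proved.

If $W$ is a Coxeter group, then $\hh\cong\hh^*$ and $E(u^{-1})=(-u)^{-n}[\det]\,E(u)$. So $[\det]\cdot f(q^{-1},t^{-1})$ also solves \eqref{triangular}, and it is a multiple of $f$. The factor is a monomial, because the trivial character has a monomial coefficient in each. This proves (e), and with it Theorem~\ref{main}.

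\subsection{}\label{adapted} We now take $W=G(r,1,n)$ and fix $\gamma$. Let $c$ equal $1$ on the conjugates of transpositions, and equal $\frac1r\sum_i\gamma_i\zeta^{-ip}$ on $\zeta_j^p$ for $0<p<r$. This parameter is real. The sum of the conjugates of transpositions acts on $\lambda$ by $r$ times the sum of the contents $\ct(b)$ of its boxes, so
$$z(\lambda)=\sum_i\sum_{b\in\lambda^i}\big(r\ct(b)+\gamma_i\big)-\frac nr\sum_i\gamma_i .$$
Adding a box $b$ to $\lambda^i$ replaces the element $a-r$ of \eqref{beads} by $a=r\ct(b)+\gamma_i$. This adds to $\pi_\gamma(\lambda)$ a ribbon whose contents are $a-r+1,\dots,a$, up to a translation depending only on $\gamma$. Hence the sum of the contents of $\pi_\gamma(\lambda)$ is $r\,z(\lambda)$ plus a constant depending only on $\gamma$ and $n$ (compare \cite{Gor2}). The sum of contents is strictly increasing for dominance, so $\nu>_\gamma\mu$ implies $z(\nu)>z(\mu)$.

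These inequalities persist for nearby real parameters. For parameters in a dense Zariski open set, the spectrum of the center of the Cherednik algebra is smooth, and each central character belongs to a single irreducible module, which affords the regular representation \cite[Theorem 1.7 and Corollary 1.14]{EtGi}. A non-empty open set of real parameters is Zariski dense, so adapted parameters exist.

Let $c$ be any adapted parameter. By Theorem~\ref{main}(c), $L_c(\lambda)$ affords the regular representation, so Theorem~\ref{main} applies to the module $L$ of Theorem~\ref{wreath}. The conditions \eqref{haiman} imply \eqref{triangular}. Thus $\tilde H^\gamma_\lambda$ is a multiple of $\ch\gr L$, and the normalizations make them equal.

\subsection{}\label{orthogonal} To identify $\gr L$ as a module we use the following observation. If $M$ and $N$ are bigraded modules, and no irreducible representation of $W$ occurs in both $H_*(x;M)$ and $H^*(y;N)$, then $\Ext^*_A(M,N)=0$.

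Indeed, filter $M$ by the degree in $y$. The subquotients are killed by the $y_i$, and their direct sum is $M$ as a $\CC[\hh]\rtimes W$-module. Their minimal graded free resolutions over $\CC[\hh]$ are therefore finite resolutions by sums of the $A$-modules $\CC[\hh]\otimes\nu=\Delta_0(\nu)$, with $\nu$ occurring in $H_*(x;M)$. Now apply \eqref{ext} with parameter $0$.

\subsection{}\label{procesi} We recall what we need from \cite[\S1.1 and \S2]{BeFi}. To each $r$-core is attached a projective symplectic resolution $\mathcal Y$ of $(\hh\oplus\hh^*)/W$. It carries an action of $T=(\CC^\times)^2$, with fixed points indexed by $\Irr W$. The \emph{Procesi bundle} $\PP$ is a $T$-equivariant vector bundle of rank $|W|$ on $\mathcal Y$ with an action of $A$. The functor $\Phi=R\Gamma(\PP\otimes\cdot)$ is an equivalence between the bounded derived categories of coherent sheaves on $\mathcal Y$ and of finitely generated $A$-modules. It is linear over $\CC[\hh\oplus\hh^*]^W$, and it has a $T$-equivariant version.

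Theorem 1.1 of \cite{BeFi} bounds the supports of the isotypic components of $\PP/\sum x_i\PP$ and $\PP/\sum y_i\PP$. These sheaves are supported in dimension $n$, so the $x_i$ and the $y_i$ are each regular sequences on $\PP$. The derived fibers of the two quotients at a fixed point $\mu$ thus compute the Koszul homology of the fiber $\PP_\mu$. In our notation, with $\gamma$ the corresponding tuple, that theorem gives the homological form of \eqref{haiman}: only $\nu\ge_\gamma\mu$ occur in $H_*(x;\PP_\mu)$, and only $\nu\le_\gamma\mu$ occur in $H^*(y;\PP_\mu)$.

Let $R=\gr L$ and $\mu\ne\lambda$. By \eqref{homological} and \ref{orthogonal}, we have $\Ext^*_A(R,\PP_\mu)=0$ if $z(\mu)\le z(\lambda)$, and $\Ext^*_A(\PP_\mu,R)=0$ if $z(\mu)>z(\lambda)$. Since $\PP_\mu$ is the image under $\Phi$ of the skyscraper sheaf at $\mu$, in either case $\mu$ is outside the support of $\Phi^{-1}(R)$. This support is closed and $T$-stable, and it lies in the projective fiber of $\mathcal Y$ over the origin. A projective $T$-variety of positive dimension has at least two fixed points, so the support is the point $\lambda$. On sheaves supported there, $\Phi$ is exact and sends a sheaf of length $p$ to a module of dimension $p|W|$. Hence $\Phi^{-1}(R)$ is a skyscraper sheaf of length one, and $R\cong\PP_\lambda$ up to shift. This finishes the proof of Theorem~\ref{wreath}.

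\subsection{The filtration generated by the invariant vector} Suppose that $L$ affords the regular representation, and let $v$ span $L^W$. The filtration used in \cite{Gri} has as its $l$th term the span of the vectors obtained from $v$ by applying at most $l$ of the $x_i$ and $y_i$. For $W=S_n$ and $c=1$ its character is $\tilde H_\lambda$, by \cite{Gri} and the $n!$ theorem. The weight of a good filtration depends only on its character, so by Theorems~\ref{wreath} and \ref{main}(a) this is the canonical filtration. Thus $R_1(\lambda)$ is a shift of the Garsia-Haiman module, and parts (c) and (e) of Theorem~\ref{main} specialize to statements (c) and (d) of the main theorem of \cite{Gri}.

For $W=G(2,1,2)$ the two filtrations differ. Take $\lambda=\hh$, and let $c'=c$ be a generic real parameter. The degree one part $\hh^*\otimes\hh$ of $\Delta_c(\hh)$ is the sum of the four linear characters. None of them lies in the family of $\hh$, so all four survive in $L$. The graded pieces of $L$ are then $L^0\cong\hh$, this sum $L^1$, and $L^2\cong\hh$. By irreducibility, each of the four lines in $L^1$ is mapped onto $L^0$ by the span of the $y_i$ and onto $L^2$ by the span of the $x_i$. The filtration generated by $v$ therefore has quotients of dimensions $1,4,3$. By Theorems~\ref{wreath} and \ref{main}(e), its character is not a wreath Macdonald polynomial for any $\gamma$.

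Consider instead the filtration that starts with the two lines on which $\theta>0$ and then adds $L^0\oplus L^2$. A submodule of its associated graded module that contains one of these lines also contains the two lines on which $\theta<0$. Since $\theta(\hh)=0$, this module is semistable. So this filtration is the canonical one, and its quotients have dimensions $2,4,2$.

\end{document}
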